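\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LTd}{\mathfrak{t}^*}
\newcommand{\Wext}{\widetilde{W}^{\mathrm{aff}}}
\newcommand{\Br}{\mathrm{Br}}
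\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\res}{res}

\title{Stratification of $G$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a connected reductive group $G$ in characteristic zero, we classify the two-sided ideals of the convolution category $\D(G)$: they correspond to the subsets of a set $\widehat G$, the categorical dual of $G$. Every category with a $G$-action therefore has a support in $\widehat G$, and the nondegenerate categories are those supported on one particular subset. The fibers of $\widehat G$ over infinitesimal characters are Noetherian spaces, and the closed points of the unipotent fiber are the two-sided Kazhdan--Lusztig cells. Along the way, we also:
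\begin{enumerate}
\item Prove that a smooth rigid monoidal DG category satisfying a finiteness condition is stratified by its Balmer spectrum, and that this spectrum is Noetherian. This applies to the finite Hecke categories of every type and monodromy.
\item Prove that the associated homological residue categories of its center have simple unit and finite length.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main Results}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic zero. A \textit{$G$-category} is a module category for the monoidal DG category $(\D(G),\star)$ of $\D$-modules on $G$. The natural classes of $G$-categories are cut out by asking that certain $\D$-modules act by zero. For instance, for simply connected $G$, Gannon \cite{Gan} calls a $G$-category \textit{nondegenerate} if it has no invariants for the derived subgroup of any rank one parabolic. He classifies these categories, and regards them informally as a dense open subset of all $G$-categories.

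This raises the question of what the ambient space is, and of which other vanishing conditions exist. We answer it in terms of the following notion.

\begin{Definition}
An \textit{ideal} of a monoidal DG category is a full subcategory closed under colimits, shifts, and multiplication on either side by arbitrary objects. We write $\gen N$ for the ideal generated by $N$, and $\supp N$ for the set of minimal nonzero ideals contained in $\gen N$. The \textit{categorical dual} $\widehat G$ is the set of minimal nonzero ideals of $\D(G)$.
\end{Definition}

Fix a Borel subgroup $B$ with maximal torus $T$, and let $\Wext=X^\bullet(T)\rtimes W$ act on the set $|\LTd|$ of all points of the scheme $\LTd$. For a character $\lambda$ of $\mathfrak t$, let $\sH_\lambda$ be the finite Hecke category, that is, the category of bounded coherent objects in $\D(B_\lambda\backslash G/_\lambda B)$. Recall \cite{Bal,NVY} that a proper thick two-sided ideal $\mathfrak p$ of such a category is \textit{prime} if $X\star\sH_\lambda\star Y\subseteq\mathfrak p$ forces $X\in\mathfrak p$ or $Y\in\mathfrak p$. The \textit{Balmer spectrum} $\Spc\sH_\lambda$ is the space of primes, with basic closed sets $\{\mathfrak p: X\notin\mathfrak p\}$.

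\begin{Theorem}\label{Main}
We have the following:
\begin{enumerate}
\item Sending a subset of $\widehat G$ to the ideal it generates is a bijection
\[\{\text{subsets of }\widehat G\}\xrightarrow{\ \sim\ }\{\text{ideals of }\D(G)\}.\]
\item For all $N,N'\in\D(G)$, the ideal generated by $N\star\D(G)\star N'$ corresponds to $\supp N\cap\supp N'$.
\item There is a decomposition $\widehat G=\coprod_{\lambda\in|\LTd|/\Wext}\widehat G_\lambda$. For $\lambda\in\LTd(k)$, the space $\Spc\sH_\lambda$ is Noetherian and $\widehat G_\lambda$ is canonically a closed subset of it. For any other point, $\widehat G_\lambda$ is a quotient of the corresponding space over an algebraic closure of $k(\lambda)$.
\item The closed points of $\widehat G_0$ are in canonical bijection with the two-sided cells of $W$.
\end{enumerate}
\end{Theorem}

No finiteness condition is imposed on the ideals in (1). We therefore obtain a support theory for arbitrary $G$-categories. Given one, say $\C$, let $\supp\C$ be the set of $x\in\widehat G$ which do not act by zero on $\C$.

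\begin{Corollary}\label{Supports}
Every $G$-category $\C$ is generated by $G$-subcategories whose supports are single points. A $\D$-module $N$ acts by zero on $\C$ if and only if $\supp N\cap\supp\C=\emptyset$. Every equivariant functor between $G$-categories with disjoint supports is zero.
\end{Corollary}

The invariants of $\C$ for a subgroup vanish exactly when the constant sheaf on that subgroup acts by zero, and likewise for twisted invariants. Thus $\supp\C$ decides the vanishing of all of them at once. In particular, $\C$ is nondegenerate if and only if its support lies in a fixed subset of $\widehat G$.

\subsection{Motivation and Survey of Known Results}
The model for Theorem \ref{Main} is Neeman's theorem \cite{NeeChrom} that, for a commutative Noetherian ring $R$, the ideals of the derived category of $R$ correspond to the subsets of $\Spec R$. Benson, Iyengar and Krause \cite{BIK} proved the analogue for modular representations of finite groups, and such results are now called stratification theorems. For a torus, the Mellin transform identifies $\D(T)$ with $\QCoh(\LTd/X^\bullet(T))$, and Theorem \ref{Main} is a form of Neeman's theorem.

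For general $G$, Ben-Zvi, Gunningham and Orem \cite{BZGO} showed that $\D(G)$ is Morita equivalent to the universal Hecke category. The idea that $G$-categories decompose over the quotient of $\LTd$ by $\Wext$ is due to Ben-Zvi and Gunningham \cite{BZG}. Gannon \cite{Gan} identified the nondegenerate quotient of the universal Hecke category with a category of ind-coherent sheaves. Dhillon and F\ae rgeman \cite{DF} attached to a dualizable $G$-category a singular support in $\mathfrak g^*$. In the additive setting, the simple transitive $2$-representations of Soergel bimodules were classified for Weyl groups in \cite{MMMTZ}; there are finitely many, and they are organized by two-sided cells. Type $A$ Hecke categories were related to Hilbert schemes in \cite{GNR}.

In the derived setting, cells account only for the closed points of $\widehat G_0$. For example, if $G$ is semisimple, then Gannon's equivalence and the singular support of \cite{AG} attach an ideal to every closed cone in the cotangent space of $\LTd/\!/W$ at the origin. To our knowledge, the ideals of $\D(G)$ had not been classified for general $G$.

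\subsection{Generalization to Smooth Monoidal Categories}
Stratification is usually proved by comparison with the spectrum of a commutative ring acting on the category. The evident candidate for $\sH_\lambda$, the ring of equivariant parameters, does not even distinguish the cells. We use homological smoothness instead.

\begin{Definition}
A monoidal DG category $\T$ over $k$ is \textit{admissible} if:
\begin{enumerate}
\item It has a compact generator $\gamma$, its unit is compact, and every compact object has left and right duals.
\item The DG algebra $\mathsf A=\uHom(\gamma,\gamma)$ is smooth, i.e.\ perfect as a bimodule over itself.
\item The ring $H^*(\mathsf A)$ is a finite module over a central subalgebra generated by finitely many elements of positive even degree.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{General}
Let $\T$ be admissible, and let $\T^c$ be its category of compact objects. Then $\Spc\T^c$ is Noetherian, and
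\[x\longmapsto\{X\in\T^c: x\notin\supp X\}\]
is a bijection from the set of minimal nonzero ideals of $\T$ to $\Spc\T^c$. The ideals of $\T$ correspond bijectively to the subsets of $\Spc\T^c$, and the ideal generated by $N\otimes\T\otimes N'$ corresponds to $\supp N\cap\supp N'$.
\end{Theorem}

No braiding is assumed, and the unit need not generate. The proof passes to the center of $\T$, where braid groups act on tensor powers, and plays the size $n!$ of the symmetric group against the exponential growth of these powers.

Several of the ingredients have antecedents. We use the residue categories of Balmer, Krause and Stevenson \cite{BKS}. The strategy of stratifying by their injective objects is that of \cite{BHSZ}, and noncommutative versions of these categories, along with the use of the center, appear in \cite{NVYhom}. The use of Schur functors under a growth hypothesis goes back to Deligne \cite{Del}, and counting braids in this way to Etingof and Penneys \cite{EP}. Theorem \ref{SimpleUnit} below is a braided form of the exact-nilpotence condition. For symmetric categories of moderate growth this condition was established by Hyslop \cite{Hys} in characteristic zero (see also \cite{ISF}), and it fails without a growth hypothesis \cite{BHR}. Lemma \ref{Functions} is in the spirit of J.~Smith's construction of finite spectra from idempotents in symmetric group algebras, see \cite{HS}.

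\begin{Remark}
We do not identify $\widehat G_\lambda$ with an explicit variety, and we do not classify the $G$-categories supported at a given point. In view of \cite{GNR}, we expect $\widehat G_0$ to be the space of irreducible closed subsets, stable under dilation of $\mathfrak t$, of the central fiber of the partial resolution of $(\mathfrak t\oplus\LTd)/W$ studied in \cite{GKO}. We neither prove nor use this.
\end{Remark}

\subsection{Outline of Paper}
Section \ref{Prelim} contains formal preliminaries. In Section \ref{Residue} we study the residue categories of the center of an admissible category. We prove Theorem \ref{General} in Section \ref{ProofGeneral}, and deduce Theorem \ref{Main} and Corollary \ref{Supports} in Section \ref{ProofMain}.

\section{Preliminaries}\label{Prelim}

\subsection{Conventions}
DG categories are $k$-linear, stable and presentable, and functors between them preserve colimits. We write $\uHom$ for the complex of maps and $\Hom$ for its zeroth cohomology. We write $\thick(X)$ for the thick subcategory generated by $X$. If $\I$ is a thick subcategory of compact objects in a compactly generated category, then the compact objects of the localizing subcategory it generates are those of $\I$, and the quotient is compactly generated. For every compact object $M$ of the quotient, $M\oplus M[1]$ is the image of a compact object \cite{NeeLoc}.

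\subsection{Atoms}
Let $\D$ be a monoidal DG category. We write $N\D F=0$ if $N\otimes Y\otimes F=0$ for all $Y$. For fixed $F$ the objects $N$ with this property form an ideal, and likewise with the roles exchanged.

\begin{Definition}
An object $F$ is an \textit{atom} if $N\D F\neq0$ implies $F\in\gen N$. We say $\D$ is \textit{stratified} if it is generated as an ideal by a set of atoms.
\end{Definition}

\begin{Lemma}\label{Atoms}
Suppose $\D$ is generated as an ideal by nonzero atoms $F_i$. Then its minimal nonzero ideals are the $\gen{F_i}$, and $\gen{F_i}\in\supp N$ if and only if $N\D F_i\neq 0$. Ideals correspond bijectively to sets of minimal ideals, and $\gen{N\otimes\D\otimes N'}$ corresponds to $\supp N\cap\supp N'$.
\end{Lemma}

\begin{proof}
Since $N=N\otimes\one$, it lies in the ideal generated by those $F_i$ with $N\D F_i\neq0$, and these belong to $\gen N$. So every ideal is generated by the $F_i$ it contains. It also follows that $N\D N\neq0$ when $N\neq0$. If $0\neq N\in\gen{F_i}$, this forces $N\D F_i\neq0$, so $\gen{F_i}$ is minimal. Distinct minimal ideals intersect in zero and hence annihilate each other, while none annihilates itself. Thus none lies in the ideal generated by the others, and the remaining claims follow.
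\end{proof}

\begin{Lemma}\label{Transfer}
The following functors send atoms to atoms:
\begin{enumerate}
\item restriction of scalars $\res:\D\otimes R\text{-mod}\to\D$, for a commutative DG algebra $R$;
\item essentially surjective monoidal functors.
\end{enumerate}
In either case (with $R\neq 0$ in the first), if the source is stratified then so is the target.
\end{Lemma}

\begin{proof}
For (1), we have $N\otimes Y\otimes\res F=\res((N\otimes R)\otimes(Y\otimes R)\otimes F)$. Moreover $\res\gen M\subseteq\gen{\res M}$ for all $M$, because the objects $Y\otimes R$ generate under colimits. Finally, $\res(N\otimes R)$ is a sum of shifts of $N$, which contains $N$ if $R\neq0$. Claim (2) is immediate.
\end{proof}

\subsection{The Center}
From now until Section \ref{ProofMain}, fix an admissible category $\T$. Its center is the $\mathbb E_2$-monoidal category of $\T$-bimodule endofunctors of $\T$ \cite[Section 5.3]{Lur}. Evaluation at $\one$ is a monoidal functor $U$ to $\T$. Let $\K^0$ be the full subcategory of central objects $X$ such that $UX$ is compact. Since $\T$ is rigid, a continuous adjoint of a bimodule functor is again a bimodule functor \cite[Chapter 1, Section 9]{GaRo}. Hence all objects of $\K^0$ are dualizable. Put $\Z=\Ind\K^0$ and extend $U$ continuously to $\Z\to\T$. Its right adjoint $U^R$ is continuous.

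\begin{Proposition}\label{Center}
The functor $U$ has a left adjoint $U^L$. The compact object $\Gamma=U^L\gamma$ satisfies the following:
\begin{enumerate}
\item The subcategory $\thick(\Gamma)$ is a thick ideal of $\K^0$, and $\gen{U\Gamma}=\T$.
\item For all $N\in\T$, we have $UU^RN\in\gen N$.
\item For $X\in\K^0$ there is a constant $C$ with $\dim_k\End(\Gamma\otimes X^{\otimes n})\leq C^n$ for all $n\geq1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
On the center, $U$ is precomposition with the multiplication $m:\T\otimes\T\to\T$, whose source is the free bimodule. So precomposition with the right adjoint $m^R$ is left adjoint to it. The underlying object of its value on $X$ is the image of $m^R(\one)$ under $a\boxtimes b\mapsto a\otimes X\otimes b$. Now $m^R(\one)$ is the unit of a self-duality of $\T$ \cite[loc.\ cit.]{GaRo}, so it is compact by smoothness. Hence this left adjoint carries $\T^c$ into $\K^0$, and its ind-extension is the desired $U^L$.

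The argument also shows that $UU^L$ lies in the thick subcategory of endofunctors generated by the $a\otimes(-)\otimes b$ with $a,b$ compact. On compact objects $U^R$ is obtained from $U^L$ by conjugating with duality, so the same holds for $UU^R$. This proves (2).

By rigidity, both adjoints satisfy the projection formula. Thus $U^L(X)\otimes Y=U^L(X\otimes UY)$, and $\thick(\Gamma)=\thick(U^L\T^c)$ is an ideal. The unit $\one=U\one$ is a retract of $UU^LU\one$, which gives (1).

For $Y\in\T^c$ put $\nu(Y)=\sum_j2^{-|j|}\dim\Hom(\gamma,Y[j])$. This is finite, since $H^*(\mathsf A)$ has polynomial growth. For fixed $X'\in\T^c$ we have $\gamma\otimes X'^\vee\in\thick(\gamma)$, so $\nu(Y\otimes X')\leq C'\nu(Y)$ with $C'$ independent of $Y$. Now (3) follows from
\[\End(\Gamma\otimes X^{\otimes n})=\Hom\big(\gamma,\,U\Gamma\otimes(UX)^{\otimes n}\otimes(UX^\vee)^{\otimes n}\big).\qedhere\]
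\end{proof}

It is convenient to work $2$-periodically. Let $\beta$ be a variable of degree two. For a commutative $k$-algebra $R$, put
\[\T_R=\T\otimes R[\beta^{\pm1}]\text{-mod},\qquad \Z_R=\Z\otimes R[\beta^{\pm1}]\text{-mod}.\]
In particular, $\T_k$ is the periodization of $\T$. Let $\K_R$ be the homotopy category of compact objects of $\Z_R$. It is rigid and braided, and the image of $\K^0$ generates it as a thick subcategory. The functors $U,U^L,U^R$ and parts (1) and (2) of Proposition \ref{Center} are preserved by this base change.

If $K$ is a field, the \textit{size} of $F\in\T_K$ is $\dim_K\Hom(\gamma,F\oplus F[1])$. An object of finite size is compact, because by smoothness it lies in the thick subcategory generated by $\gamma\otimes_k\uHom(\gamma,F)$.

\subsection{Reminder on Residue Categories}
We recall some constructions from \cite[Section 2]{BKS}. They are stated there for symmetric categories, but those we need use only a braiding. Let $K\supseteq k$ be a field, and let $\mathrm{mod}\,\K_K$ be the abelian category of finitely presented contravariant functors on $\K_K$. Its objects are the images of morphisms of $\K_K$, and it has a right exact braided tensor product. Each $N\in\Z_K$ gives a flat ind-object $\hat N=\Hom(-,N)$. A \textit{Serre ideal} is a Serre subcategory stable under tensoring with $\K_K$. If $N\neq0$, the objects killed by $-\otimes\hat N$ form a proper Serre ideal, the \textit{annihilator} of $N$.

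\begin{Definition}
A \textit{point} of $\Z_K$ is a maximal proper Serre ideal which does not contain $\Gamma$. We denote it by the homological functor $h:\K_K\to\A$ to the quotient category.
\end{Definition}

The functor $h$ extends to a monoidal homological functor $\Z_K\to\Ind\A$ which preserves filtered colimits.

\begin{Lemma}\label{Basic}
We have the following:
\begin{enumerate}
\item If $P\in\A$ is nonzero and dualizable, then $P\otimes-$ is faithful and $P^\vee\otimes P\to\one$ is an epimorphism.
\item If $f:X\to\one$ is a map in $\K_K$ and $hf$ is not an epimorphism, then $h(f^{\otimes n})=0$ for some $n$.
\item If $\I\subseteq\K_K$ is a thick ideal and $X\in\thick(\Gamma)\setminus\I$, then some point kills $\I$ but not $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The objects killed by $P$ form a proper Serre ideal of $\A$, which is therefore zero. It contains the cokernel of evaluation, and (1) follows. The objects $M$ such that $h(f^{\otimes n})\otimes M=0$ for some $n$ form a Serre ideal containing $\operatorname{coker}(hf)\neq0$. So it contains $\one$, which is (2).

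For (3), let $\one'$ be the localization of $\one$ away from $\I$. Then $X\otimes\one'\neq0$. Its annihilator contains $\I$ and the cokernel of $X^\vee\otimes X\to\one$. Any maximal Serre ideal containing this annihilator does not contain $X$, and hence does not contain $\Gamma$.
\end{proof}

\section{Structure of the Residue Categories}\label{Residue}
Throughout this section we fix a point $h:\K_K\to\A$, and often omit $h$ from the notation for objects.

\subsection{Braid Group Actions}
For a partition $\mu$ of $n$, regard the Specht module $S^\mu$ as a module for the braid group $\Br_n$. If $\Br_n$ acts on an object $M$ of a $k$-linear abelian category, let $\Sigma(M)$ be the set of $\mu$ such that the annihilator of $M$ in $k\Br_n$ kills $S^\mu$. The annihilator of $S^\mu$ is a maximal ideal. Hence $\mu\notin\Sigma(M)$ if and only if some $b\in k\Br_n$ kills $M$ and acts as the identity on $S^\mu$. For the same reason, $\Sigma(M)=\Sigma(M')\cup\Sigma(M/M')$ for a stable subobject $M'$.

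For an object $X$ of a braided abelian category, put $\sigma(X)=\bigcup_{n\geq0}\Sigma(X^{\otimes n})$. If $0\to X'\to X\to X''\to0$ is an exact sequence of dualizable objects, then $X^{\otimes n}$ has an equivariant filtration with associated graded $(X'\oplus X'')^{\otimes n}$. Therefore
\begin{equation}\label{Exact}
\sigma(X)=\sigma(X'\oplus X'').
\end{equation}
Let $\Br_{1,n-1}\subseteq\Br_n$ be the subgroup of braids whose permutation fixes $1$. It maps to $\Br_{n-1}$ by forgetting the first strand. If $\Br_{n-1}$ acts on $M$, the branching rule gives
\begin{equation}\label{Box}
\Sigma\big(\mathrm{Ind}_{\Br_{1,n-1}}^{\Br_n}M\big)\supseteq\{\text{partitions obtained by adding a box to an element of }\Sigma(M)\}.
\end{equation}

\begin{Lemma}\label{Growth}
Let $X\in\K_K$.
\begin{enumerate}
\item If $X'\to X\to X''$ is an exact triangle in $\K_K$, then $\sigma(X)\subseteq\sigma(X'\oplus X'')$.
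\item The algebra $k\Br_n$ acts on $hX^{\otimes n}$ through a finite-dimensional quotient. There is a constant $C$ such that $\dim S^\mu\leq C^{|\mu|}$ for all $\mu\in\sigma(X)$.
\item The set $\sigma(X)$ is not closed under adding boxes. In particular, $\sigma(X\oplus\one)\not\subseteq\sigma(X)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Filtered objects of $\Z_K$ form an $\mathbb E_2$-monoidal category, and the underlying object and associated graded functors are $\mathbb E_2$-monoidal. So if $X$ has a finite filtration with associated graded $X_0$, then $hX^{\otimes n}$ has a finite equivariant filtration by subquotients of $hX_0^{\otimes n}$. This proves (1).

Every $X$ is a retract of such a filtered object with $X_0$ coming from $\K^0$. As $h\Gamma\otimes-$ is faithful, Proposition \ref{Center}(3) shows that the annihilator of $hX_0^{\otimes n}$ has codimension at most $C^n$. A power of this ideal kills $hX^{\otimes n}$, and has finite codimension since $k\Br_n$ is finitely generated. This proves (2).

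The set $\sigma(X)$ contains the empty partition. By (2) it does not contain all partitions, since $\sum_{|\mu|=n}(\dim S^\mu)^2=n!$. The last claim follows from \eqref{Box}, as the object induced from $\one\otimes X^{\otimes n-1}$ is a summand of $(X\oplus\one)^{\otimes n}$.
\end{proof}

We will use the following consequence of (2). If $\mu\in\sigma(X)$ and $b$ acts as the identity on $S^\mu$, then the generalized $1$-eigenspace of $b$ is a nonzero summand of $hX^{\otimes|\mu|}$.

\subsection{Simplicity of the Unit}
This subsection is devoted to the following theorem.

\begin{Theorem}\label{SimpleUnit}
The unit of $\A$ is a simple object.
\end{Theorem}

Call an object \textit{transparent} if its double braiding with every object is the identity. A \textit{line} is a transparent invertible object whose self-braiding is $1$ (even) or $-1$ (odd). For instance, $\one[1]$ is an odd line. An \textit{extension} of $\A$ is a nonzero $k$-linear braided abelian category $\cG$, with right exact tensor product and with every object a quotient of a flat one, together with a right exact braided functor $\A\to\cG$ preserving transparent objects. If $\ell$ is an even line in $\cG$, then
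\begin{equation}\label{Lines}
\sigma((\ell\otimes Y)\oplus V)=\sigma(Y\oplus V),
\end{equation}
because the parts of degree $j$ in $Y$ of the two tensor powers differ, equivariantly, by the factor $\ell^{\otimes j}$.

\begin{Lemma}\label{Ext}
Let $\cG$ be an extension of $\A$.
\begin{enumerate}
\item Subobjects of transparent objects are transparent.
\item If $0\to X'\to X\to X''\to0$ is exact and $X,X''$ are dualizable, then $X'$ is dualizable and the dual sequence is exact. The sequence remains exact in any further extension.
\item For $Y\in\K_K$ and $0\neq N\in\cG$, we have $\Sigma(N\otimes Y^{\otimes n})=\Sigma(hY^{\otimes n})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Transparency can be tested against flat objects, which gives (1).

In (2), $X''$ is flat, so the sequence stays exact after tensoring with any object. The dual of an epimorphism is a monomorphism. Let $Y$ be the cokernel of $X''^\vee\to X^\vee$. The coevaluation and evaluation of $X$ induce maps $\one\to X'\otimes Y$ and $Y\otimes X'\to\one$, which inherit the triangle identities. In a further extension, $X'\to X$ is still dual to an epimorphism.

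In (3), one inclusion is clear. For the other, suppose $\mu\in\Sigma(hY^{\otimes n})$ and $b$ kills $N\otimes Y^{\otimes n}$ while acting as the identity on $S^\mu$. The generalized $1$-eigenspace $P\in\A$ of $b$ is nonzero and dualizable, and $N\otimes P=0$. This is impossible since $P\otimes P^\vee$ surjects onto $\one$.
\end{proof}

\begin{Lemma}\label{Reduced}
Let $M\in\cG$ be a nonzero transparent quotient of $Y\otimes\ell$, with $Y\in\K_K$ and $\ell$ a line. Then $M^{\otimes n}\neq0$ for all $n$.
\end{Lemma}

\begin{proof}
Nonzero tensor powers of $M$ satisfy the same hypothesis, so it suffices to prove $M\otimes M\neq0$. We may take $\ell=\one$. Suppose that $M\otimes M=0$, and let $Y'=\ker(Y\to M)$. Then $Y'\otimes M\to Y\otimes M$ is an epimorphism. Consider the equivariant map
\[Y^{\otimes n}\longrightarrow\bigoplus_{i=1}^nY^{\otimes i-1}\otimes M\otimes Y^{\otimes n-i}=\mathrm{Ind}_{\Br_{1,n-1}}^{\Br_n}(M\otimes Y^{\otimes n-1}).\]
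It is an epimorphism, because $Y'^{\otimes i-1}\otimes Y\otimes Y'^{\otimes n-i}$ maps onto the $i$th summand and to zero in the others. As $M$ is transparent, $\Br_{1,n-1}$ acts on $M\otimes Y^{\otimes n-1}$ through $\Br_{n-1}$. By \eqref{Box} and Lemma \ref{Ext}(3), $\sigma(Y)$ is closed under adding boxes. This contradicts Lemma \ref{Growth}(3).
\end{proof}

\begin{Lemma}\label{Splitting}
Let $u:A\to X$ be a map in $\K_K$ such that $\operatorname{coker}(hu)$ is transparent. Every extension of $\A$ has a further extension in which there is a filtration $X=X_0\supseteq\dots\supseteq X_p=\im u$ by dualizable objects whose successive quotients are lines.
\end{Lemma}

\begin{proof}
Suppose that $X_0\supseteq\dots\supseteq X_i\supseteq\im u$ have been constructed in $\cG$, that $M=X_i/\im u$ is nonzero, and that $X_i$ is a quotient of an object of $\K_K$ tensored with a line. The object $M$ is transparent, so symmetric groups act on its tensor powers. If $\operatorname{Sym}^nM$ and $\Lambda^nM$ both vanished, then so would $M^{\otimes n^2}$, since a partition of $n^2$ has a row or column of length at least $n$. By Lemma \ref{Reduced}, all symmetric powers of $M'$ are therefore nonzero for one of $M'=M$ and $M'=M[1]$.

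Let $\mathcal O=\operatorname{Sym}M'$, a transparent graded commutative algebra. Let $\cG'$ be the category of bounded below graded $\mathcal O$-modules, modulo the Serre ideal of modules killed by $\mathcal O_{\geq n}$ for some $n$. The tensor product descends to $\cG'$, as one sees using flat resolutions. The unit is nonzero, so $\cG'$ is an extension. In it, $\mathcal O(1)$ is a line and $M'\otimes\mathcal O\to\mathcal O(1)$ is an epimorphism. Thus $M$ has a line quotient $\ell$ in $\cG'$.

Put $X_{i+1}=\ker(X_i\to\ell)$. It is dualizable and contains $\im u$. The kernel of an epimorphism $\pi:V\to\one$ from a dualizable object is the image of $\pi\otimes1-1\otimes\pi$. Applying this to $V=X_i\otimes\ell^{-1}$ shows that $X_{i+1}$ is again a quotient of an object of $\K_K$ tensored with a line.

The process terminates. Indeed, after $i$ steps, \eqref{Exact}, \eqref{Lines} and Lemma \ref{Ext}(3) show that $\sigma(X\oplus X[1])$ contains $\sigma(\one^{\oplus i})$, the set of partitions with at most $i$ rows. The dimensions of the corresponding Specht modules grow at exponential rate $i$, so Lemma \ref{Growth}(2) bounds $i$.
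\end{proof}

\begin{proof}[Proof of Theorem \ref{SimpleUnit}]
Every subobject of $\one$ is the image of $hf$ for some $f:X\to\one$ in $\K_K$. Suppose that $hf$ is neither zero nor an epimorphism, and form the triangle $A\xrightarrow{u}X\xrightarrow{f}\one$. In the dual triangle $X^\vee[-1]\to A^\vee[-1]\xrightarrow{f'}\one$, the map $hf'$ is also neither zero nor an epimorphism. The cokernels of $hu$ and $hu^\vee$ embed in $\one$ and $\one[1]$, so they are transparent. Apply Lemma \ref{Splitting} to $u$ and then to $u^\vee$. We obtain an extension $\cG$ in which $\im u$ is dualizable, $X$ is filtered by $\im u$ and $p$ lines, and $A$ is filtered by $\im u$ and $q$ lines.

We claim that $p\neq q$. For a dualizable object $V$, let $d(V)\in\End(\one)$ be the composite of coevaluation, braiding and evaluation. If $V$ has a finite filtration with dualizable graded pieces, then this composite is a filtered endomorphism of the unit, so $d(V)=d(\operatorname{gr}V)$. Thus $d$ is additive both on triangles in $\K_K$ and on exact sequences of dualizable objects in $\cG$. It takes the value $\pm1$ on lines. So $1=d(X)-d(A)$ is a sum of $p+q$ signs in the nonzero $k$-algebra $\End_\cG(\one)$. As $k$ has characteristic zero, $p+q$ is odd. Replacing $f$ by $f'$ if necessary, we may assume $p>q$.

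Put $Y^\pm=Y\oplus Y[1]$. For $Y,Y'\in\K_K$, write $Y\preceq Y'$ if $\sigma((Y\oplus V)^\pm)\subseteq\sigma((Y'\oplus V)^\pm)$ for all $V\in\K_K$. This preorder is compatible with direct sums. Computing in $\cG$ by \eqref{Exact}, \eqref{Lines} and Lemma \ref{Ext}(3), we find that for every $Y$,
\[(A\otimes Y)\oplus Y^{\oplus p}\preceq(X\otimes Y)\oplus Y^{\oplus q}.\]
Choose $n$ with $h(f^{\otimes n})=0$, and take $Y=\bigoplus_{0\leq i<n}X^{\otimes i}$. The fiber $A_n$ of $f^{\otimes n}$ has a filtration with associated graded $A\otimes Y$, and $hA_n$ is an extension of $X^{\otimes n}$ by $\one[-1]$. Hence $X^{\otimes n}\oplus\one\preceq A_n\preceq A\otimes Y$. Since $(X\otimes Y)\oplus\one\cong X^{\otimes n}\oplus Y$, we obtain
\[X^{\otimes n}\oplus Y^{\oplus p}\oplus\one^{\oplus2}\preceq(A\otimes Y)\oplus Y^{\oplus p}\oplus\one\preceq X^{\otimes n}\oplus Y^{\oplus q+1}\preceq X^{\otimes n}\oplus Y^{\oplus p}.\]
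This contradicts Lemma \ref{Growth}(3).
\end{proof}

In particular $\kappa(h):=\End_\A(\one)$ is a field. Moreover, a tensor product of nonzero maps between dualizable objects of $\A$ is nonzero, since such maps are adjoint to epimorphisms onto $\one$.

\subsection{Finite Length}

\begin{Proposition}\label{Length}
Every object of $\A$ has finite length. For $X\in\K^0$, the length of $hX$ is bounded independently of $K$ and $h$.
\end{Proposition}

\begin{proof}
The second claim implies the first. Let $0=M_0\subsetneq\dots\subsetneq M_m=hX$. Choose dualizable objects $A_i,B_i$, maps $a_i:A_i\to hX$ with image $M_i$, and maps $b_i:hX\to B_i$ with kernel $M_{i-1}$. Then $b_ia_i\neq0$, and $b_ja_i=0$ for $j>i$.

Let $n=mr$, and let $\Omega$ be the set of words in which each of $1,\dots,m$ occurs $r$ times. For $\omega\in\Omega$, let $a_\omega$ and $b_\omega$ be the corresponding tensor products. Then $b_{\omega'}a_\omega\neq0$ if and only if $\omega'=\omega$, because otherwise some letter of $\omega'$ exceeds the corresponding letter of $\omega$. Fix $\omega_0$, and choose a braid $\tau_\omega$ which rearranges $\omega_0$ into $\omega$. By naturality of the braiding, $b_{\omega'}\tau_\omega a_{\omega_0}\neq0$ if and only if $\omega'=\omega$. So the $\tau_\omega$ are linearly independent on $hX^{\otimes n}$, and Proposition \ref{Center}(3) gives $(mr)!/(r!)^m\leq C^{mr}$. Letting $r\to\infty$, we get $m\leq C$.
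\end{proof}

\subsection{The Atom Attached to a Point}
Call $N\in\Z_K$ \textit{$h$-injective} if $\Hom(-,N)$ kills every morphism of $\K_K$ which $h$ kills. Such objects are stable under tensoring with compact objects, by duality, and under filtered colimits. So they are stable under tensoring with arbitrary objects.

If $N$ is $h$-injective, then $\hat N$ is an exact contravariant functor on $\A$. Since the objects of $\A$ are Noetherian, it is injective in $\Ind\A$, and hence in the category of all $\K_K$-modules. By \cite[Theorem 1.8, Corollary 1.9]{Kra} (compare \cite[Section 2]{BKS}), the $h$-injective objects are therefore identified by $h$ with the injective objects of $\Ind\A$, and
\[\Hom(N',N)=\Hom(hN',hN)\qquad\text{for all }N'\in\Z_K.\]
Let $E_h$ be the $h$-injective object corresponding to the injective hull of $\one$.

\begin{Lemma}\label{Inj}
If $N$ is nonzero and $h$-injective, then $\gen N=\gen{E_h}$ and $UN\neq0$. The object $UE_h$ is an atom of $\T_K$.
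\end{Lemma}

\begin{proof}
Choose a compact $X$ with $\Hom(X,N)\neq0$. Then $\one$ embeds in $h(N\otimes X^\vee)$, so $E_h$ is a summand of $N\otimes X^\vee$. Conversely, $hN$ is a sum of injective hulls of simple objects. Each simple object embeds in some $hY$, so its hull is a summand of $h(Y\otimes E_h)$. Thus $\gen N=\gen{E_h}$. Next, $\Gamma^\vee\otimes\Gamma\otimes X$ lies in $\thick(\Gamma)$ and surjects onto $X$ in $\A$. Hence $\uHom(\gamma,UN)=\uHom(\Gamma,N)\neq0$.

Now suppose $M\otimes Y\otimes UE_h\neq0$ in $\T_K$. After tensoring on the left with a compact object, we find $M'\in\gen M$ with $\Hom(\one,M'\otimes UE_h)\neq0$. Then $U^RM'\otimes E_h=U^R(M'\otimes UE_h)$ is nonzero and $h$-injective, so $E_h\in\gen{U^RM'}$. By Proposition \ref{Center}(2), $UE_h\in\gen{UU^RM'}\subseteq\gen M$.
\end{proof}

\section{Proof of Theorem \ref{General}}\label{ProofGeneral}
The main task is to show that the atoms $UE_h$ generate. We first show that they occur in a single family of finite type, which permits Noetherian induction. We then show that each $\gen{E_h}$ contains an object which is compact after localizing at $h$.

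\subsection{Rational Points}
Let $K\subseteq L$ be fields. A point $h'$ of $\Z_L$ \textit{extends} a point $h$ of $\Z_K$ if its Serre ideal pulls back to that of $h$. There is then an exact faithful braided functor $\A\to\A'$. A point $h$ of $\Z_K$ is \textit{rational} if $\kappa(h)=K$. By the description of maps in a Serre quotient, every $z\in\kappa(h)$ can be \textit{represented} by maps $f,g:X\to\one$ in $\K_K$ such that $hf$ is an epimorphism and $hg=z\cdot hf$.

\begin{Proposition}\label{Rational}
Every point extends to a rational point over an algebraically closed field.
\end{Proposition}

\begin{proof}
Let $z\in\kappa(h)$ be represented by $f,g$, and let $L$ be an algebraic closure of $K(z)$. We first extend $h$ to $L$ in such a way that $z$ becomes the scalar $z\in L$.

Let $z_E$ be the endomorphism of $E_h$ inducing $z$ on $hE_h$, so that $g\otimes E_h=z_E\circ(f\otimes E_h)$. Put $E=E_h\otimes_KL$ and $t=z_E\otimes1-1\otimes z$, and form the triangle
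\[E\xrightarrow{\ t\ }E\xrightarrow{\ i\ }E'\xrightarrow{\ \delta\ }E[1].\]
Then $E'\neq0$, since $t$ is not invertible on $\Hom(\one,E)=\kappa(h)\otimes_KL$. The map $\varphi=g-zf$ of $\K_L$ satisfies
\[\varphi\otimes E=t\circ(f\otimes E)=(f\otimes E)\circ(X\otimes t).\]
Hence $\delta\circ(\varphi\otimes E')=0$ and $(\varphi\otimes E')\circ(X\otimes i)=0$. By the first identity $\varphi\otimes E'$ factors through $i$, and then the second gives $\varphi^{\otimes2}\otimes E'=0$.

Choose a maximal Serre ideal containing the annihilator of $E'$. It contains the image of the Serre ideal of $h$, since that kills $\hat E$ and $\hat E'$ is the image of $E'$ under a homological functor; explicitly, $\hat E'$ is an extension of subquotients of shifts of $\hat E$, so it vanishes on any object whose identity $h$ kills, and if $h\psi=0$ then $\psi^{\otimes 2}\otimes E'=0$ by the argument just given. We verify from these two facts that we have a point extending $h$. First apply them to $\psi:\one\to\cone(\Gamma^\vee\otimes\Gamma\to\one)$. In the quotient, $\psi^{\otimes2}$ vanishes, so $\psi$ is not an isomorphism and $\Gamma$ is nonzero. Thus we have a point $h'$. By Theorem \ref{SimpleUnit}, $h'(\psi^{\otimes2})=0$ implies $h'\psi=0$. So $h'$ kills every map that $h$ kills, and extends $h$ by maximality. For the same reason $h'\varphi=0$, as desired.

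The union of a chain of extensions is a point over the union of the fields. Indeed, its residue category is the colimit of the residue categories, and so has no proper nonzero Serre ideal. Its field $\kappa$ is the union of theirs. By transfinite induction we obtain an extension over an algebraically closed field in which all elements of $\kappa(h)$ are scalars. Repeating this countably many times and taking the union proves the claim.
\end{proof}

\subsection{Boundedness}
A \textit{family} consists of a finitely generated $k$-algebra $R$ and a compact object $\E\in\T_R$ such that $\uHom(\gamma,\E)$ is perfect over $R[\beta^{\pm1}]$. Its \textit{fibers} are the objects $\E\otimes_RL$, for maps from $R$ to a field $L$. The following is a periodic analogue of the boundedness of moduli of objects in \cite{TV}.

\begin{Lemma}\label{Family}
For every $C$, there is a family having every object of size at most $C$, over every field, as a fiber.
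\end{Lemma}

\begin{proof}
Preorder the set of isomorphism classes of families by inclusion of their classes of fibers. It is directed, by taking products of rings. Suppose that for each family $i$ there is an object $F_i\in\T_{L_i}$ of size at most $C$ which is not a fiber of $i$. Choose an ultrafilter containing all the sets $\{i:i\geq j\}$. Let $L$ be the ultraproduct of the $L_i$, and let $F=\operatorname{colim}_S\prod_{i\in S}F_i\in\T_L$, where $S$ runs over the ultrafilter.

The cohomology of $\uHom(\gamma,F)$ is the ultraproduct of the cohomologies of the $\uHom(\gamma,F_i)$. So $F$ has finite size and is compact. Therefore $F=\E\otimes_RL$ for a finitely generated subring $R\subseteq L$ and a compact $\E\in\T_R$. By admissibility, each cohomology group of $\uHom(\gamma,\E)$ is a finite module over a finitely generated commutative $R$-algebra. By generic freeness, we may invert an element of $R$ so that these groups are free, necessarily of finite rank. Then $(R,\E)$ is a family $j$.

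Since $R$ is finitely presented and $\E$ is compact, the maps $R\to L$ and $\E\to F$ lift to the products over some $S$. The resulting maps $\E\otimes_RL_i\to F_i$ induce maps on $H^*\uHom(\gamma,-)$ whose ultraproduct is an isomorphism. They are therefore isomorphisms for all $i$ in a set belonging to the ultrafilter. This set contains some $i\geq j$, which is a contradiction.
\end{proof}

If $h'$ is a rational point, the size of $UE_{h'}$ is the multiplicity of $\one$ in $h'(\Gamma\oplus\Gamma[1])$. By Proposition \ref{Length} this is uniformly bounded. We may therefore fix one family $(R,\E)$ having all these objects as fibers. For each point $h$ of $\Z_k$, choose a rational extension $h'$, and a map realizing $UE_{h'}$ as a fiber. Let $y_h\in\Spec R$ be its image. The restriction of $E_{h'}$ to $\Z_k$ is $h$-injective and nonzero, so it generates $\gen{E_h}$.

\begin{Corollary}\label{Noeth}
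For $X\in\K_k$, let $s(X)$ be the set of points of $\Z_k$ which do not kill $X$.
\begin{enumerate}
\item The sets $s(X)$ satisfy the descending chain condition.
\item For every point $h$ of $\Z_k$, the field $\kappa(h)$ is finitely generated over $k$.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Lemma \ref{Inj}, $hX\neq0$ if and only if $UX\otimes UE_{h'}\neq0$. This says that $y_h$ lies in the support of the perfect module $\uHom(\gamma,UX\otimes\E)$, which is closed in $\Spec R$. This proves (1).

Let $F$ be the fiber of $\E$ over the residue field $L_0$ of $y_h$. The functor $X\mapsto\Hom(UX\otimes\gamma,F\oplus F[1])$ on $\K_k$ is cohomological and kills the maps that $h$ kills, as can be checked after extending scalars. So it is an exact functor from $\A^{\mathrm{op}}$ to finite-dimensional $L_0$-vector spaces, and it is nonzero on $\one$. Thus $\kappa(h)$ embeds over $k$ in a finite extension of $L_0$, which proves (2).
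\end{proof}

\subsection{Realizing Rational Functions}
Fix a point $h$ of $\Z_k$, and a rational extension $h'$ over an algebraically closed field $L\supseteq\kappa(h)$. Let $\I_h\subseteq\K_k$ be the thick ideal of objects killed by $h$. Let $\Z_h\subseteq\Z_k$ be its right orthogonal, and let $N\mapsto N_h=\one_h\otimes N$ be the localization onto $\Z_h$. Then $h(N_h)=hN$. If $M$ is compact in $\Z_h$, then $hM\in\A$, and $hM=0$ only if $M=0$.

\begin{Lemma}\label{Functions}
For $z\in\kappa(h)$, there is a nonzero compact object $M$ of $\Z_h$ with an action of $k[w]$ such that $w-z$ is nilpotent on $hM$.
\end{Lemma}

\begin{proof}
Represent $z$ by $f,g:X\to\one$. Let $x_0,x_1$ be the coordinates on $\mathbb P^1$, put $w=x_1/x_0$, and set
\[C=\cone\big(x_0g-x_1f:X\otimes\mathcal O\to\one\otimes\mathcal O(1)\big)\in\Z_k\otimes\QCoh(\mathbb P^1).\]
Write $C_\zeta\in\K_L$ for the fiber at $\zeta\in\mathbb P^1(L)$. For $\zeta\neq z$ we have $h'C_\zeta\cong\ker(h'f)[1]\cong h'C_\infty$. On the other hand, $h'C_z$ is an extension of $X[1]$ by $\one$. So \eqref{Exact} gives
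\[\sigma(C_z)=\sigma(C_\infty\oplus\one[1]\oplus\one).\]
By Lemma \ref{Growth}(3) there is a partition $\mu\in\sigma(C_z)\setminus\sigma(C_\infty)$, say of $n$. Choose $b\in k\Br_n$ which kills $h'C_\infty^{\otimes n}$ and acts as the identity on $S^\mu$. Let $N$ be the cone of $1-b$ on $C^{\otimes n}$. It is compact, and
\[h'N_\zeta\neq0\iff\zeta=z.\]

Let $M$ be the localization at $h$ of the object of sections of $N$ over $\mathbb A^1$. This object of sections is the colimit of the compact objects $R\Gamma(\mathbb P^1,N(j))$. The transition maps have cone $N_\infty$, which lies in $\I_h$. Hence $M\cong R\Gamma(\mathbb P^1,N)_h$ is compact in $\Z_h$.

For $\zeta\in L$, the cone of $w-\zeta$ on $M\otimes_kL$ is $\one_h\otimes N_\zeta$. So $w-\zeta$ is invertible on $h'M$ exactly when $\zeta\neq z$. In particular $M\neq0$. Since $\End(h'M)$ is finite-dimensional over $L$, the operator $w-z$ is nilpotent on $h'M$, and hence on $hM$.
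\end{proof}

\begin{Proposition}\label{Compact}
The ideal $\gen{E_h}$ contains a nonzero compact object of $\Z_h$.
\end{Proposition}

\begin{proof}
Let $z_1,\dots,z_r$ be a transcendence basis of $\kappa(h)$ over $k$. Let $M$ be the tensor product in $\Z_h$ of the objects attached to the $z_i$ by Lemma \ref{Functions}. It is nonzero and compact in $\Z_h$. The ring $k[w_1,\dots,w_r]$ acts on it, each variable through its own tensor factor, and $w_i-z_i$ is nilpotent on $hM$. So every nonzero polynomial acts invertibly on $hM$, and therefore on $M$. Thus $M$ lifts to $\Z_K$, where $K=k(w_1,\dots,w_r)$.

The spaces $\Hom(\Gamma[j],E_h\otimes M)=\Hom(h\Gamma[j]\otimes(hM)^\vee,hE_h)$ are finite-dimensional over $\kappa(h)$. The operators $w_i-z_i$ on them commute and are nilpotent, and $\kappa(h)$ is finite over $k(z_1,\dots,z_r)$ by Corollary \ref{Noeth}(2). So these spaces are finite-dimensional over $K$. Hence $U(E_h\otimes M)$ is compact in $\T_K$, and
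\[F=\Gamma\otimes E_h\otimes M=U^L(\gamma\otimes U(E_h\otimes M))\]
is compact in $\Z_K$.

Let $P=F\otimes_KM$, regarded as an object of $\Z_k$. Since $F$ is compact over $K$, the object $P$ lies in the thick subcategory generated by the $X\otimes M$ with $X\in\K_k$. So it is compact in $\Z_h$. Moreover
\[P=\Gamma\otimes E_h\otimes(M\otimes_KM)\in\gen{E_h}.\]
Finally, $M\otimes_KM$ is the iterated cone of the operators $w_i\otimes1-1\otimes w_i$ on $M\otimes M$. These are nilpotent after applying $h$, so $h(M\otimes_KM)\neq0$. By Lemma \ref{Basic}(1), $hP\neq0$.
\end{proof}

\subsection{Generation}

\begin{Proposition}\label{Generation}
The category $\T$ is generated as an ideal by the atoms $F_h=\res UE_h$, where $h$ runs over the points of $\Z_k$.
\end{Proposition}

\begin{proof}
Let $\mathcal J\subseteq\Z_k$ be the ideal generated by all the $E_h$. By Proposition \ref{Center}(1) and Lemmas \ref{Transfer} and \ref{Inj}, it suffices to show that every nonzero $X\in\thick(\Gamma)\subseteq\K_k$ lies in $\mathcal J$. By Corollary \ref{Noeth}(1), we may assume this for all $X''\in\thick(\Gamma)$ with $s(X'')\subsetneq s(X)$.

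Choose a thick ideal of $\K_k$ which is maximal among those not containing $X$. By Lemma \ref{Basic}(3), it equals $\I_h$ for some $h\in s(X)$. The fiber of $X\to X_h$ lies in the ideal generated by the $X'\otimes X$ with $X'\in\I_h$. Since $s(X'\otimes X)\subseteq s(X)\setminus\{h\}$, this fiber lies in $\mathcal J$.

Let $P$ be as in Proposition \ref{Compact}, and write $P\oplus P[1]=Y_h$ with $Y\in\K_k$. Then $Y\notin\I_h$. By maximality, $X$ lies in the thick ideal generated by $\I_h$ and $Y$. Hence $X_h\in\gen P\subseteq\mathcal J$, and so $X\in\mathcal J$.
\end{proof}

\subsection{Comparison with the Balmer Spectrum}

\begin{proof}[Proof of Theorem \ref{General}]
By Proposition \ref{Generation}, Lemma \ref{Atoms} applies to $\T$. It remains to identify the set of minimal ideals.

For $X\in\T^c$, we have $\gen{F_h}\in\supp X$ if and only if $y_h$ lies in the support of $\uHom(\gamma,X\otimes\gamma\otimes\E)$. So the sets $\supp X$ satisfy the descending chain condition. They are closed under finite unions, and $\supp X\cap\supp X'=\supp(X\otimes\gamma\otimes X')$. They are therefore the closed sets of a Noetherian topology, and $\mathfrak p_x=\{X:x\notin\supp X\}$ is prime. We must show that $x\mapsto\mathfrak p_x$ is bijective.

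Let $\mathfrak p$ be a prime, and choose $X_0\notin\mathfrak p$ with minimal support. If $X\notin\mathfrak p$, then $X_0\otimes\gamma\otimes X\notin\mathfrak p$, so $\supp X_0\subseteq\supp X$. As $X_0$ is compact, it does not lie in $\gen{\mathfrak p}$. So some $x\in\supp X_0$ lies in the support of no object of $\mathfrak p$, and then $\mathfrak p=\mathfrak p_x$.

Now suppose that $F_h$ and $F_{h_1}$ define the same prime. For $X\in\K^0$, the object $UX$ commutes with all objects of $\T$. So $hX\neq0$ if and only if $\gen{F_h}\in\supp UX$, by Lemma \ref{Inj}. Thus $h$ and $h_1$ kill the same objects of $\K^0$. Applying this to the cones of the maps $1-b$ on $X^{\otimes n}$, we see that they define the same set $\sigma(X)$ for every $X\in\K^0$.

They also kill the same morphisms of $\K^0$. Otherwise, by duality, there is $f:X\to\one$ with, say, $hf$ an epimorphism and $h_1f=0$. Let $C=\cone f$. By \eqref{Exact}, the set $\sigma(X[1]\oplus\one)$ equals $\sigma(C\oplus\one[1]\oplus\one)$ when computed with $h$, and equals $\sigma(C)$ when computed with $h_1$. This contradicts Lemma \ref{Growth}(3).

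Let $E,E_1\in\Z$ be the restrictions of $E_h,E_{h_1}$, and let $I\to\one$ be the fiber of $\one\to E$. Any composite $X\to I\to\one$ with $X\in\K^0$ is killed by $h$, hence by $h_1$. So it vanishes after tensoring with $E_1$. Writing $I$ as a filtered colimit of compact objects, we conclude that $\Hom(\Gamma[j],E_1)\to\Hom(\Gamma[j],E\otimes E_1)$ is injective for all $j$. Therefore $F_h\otimes F_{h_1}=U(E\otimes E_1)\neq0$, and the two minimal ideals coincide.
\end{proof}

\section{Proofs of Theorem \ref{Main} and Corollary \ref{Supports}}\label{ProofMain}

\subsection{Admissibility of Hecke Categories}
Let $K\supseteq k$ be algebraically closed and let $\lambda\in\LTd(K)$. Working over $K$, put $\cH_\lambda=\D(B_\lambda\backslash G/_\lambda B)$, so that $\sH_\lambda\subseteq\cH_\lambda$ is the subcategory of bounded coherent objects.

\begin{Proposition}\label{Hecke}
The category $\Ind\sH_\lambda$ is admissible over $K$. The category $\cH_\lambda$ is stratified, and its minimal ideals form a closed subset $Y_\lambda$ of the Noetherian space $\Spc\sH_\lambda$.
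\end{Proposition}

\begin{proof}
The cell $BwB$ carries a nonzero equivariant object exactly when $w\lambda\in\lambda+X^\bullet(T)$. The stabilizer of a point in $B\times B$ is connected and solvable, with maximal torus isomorphic to $T$. So the coherent objects on such a cell are generated by one rank one connection, whose endomorphism algebra is the polynomial algebra $H^*(BT)$. The $!$-extensions $\Delta_w$ of these connections generate $\sH_\lambda$ as a thick subcategory.

Convolution preserves $\sH_\lambda$, since $G/B$ is proper. Each $\Delta_w$ is invertible, being the kernel of an intertwining functor (\cite{BB}; compare \cite[Section 3]{LY}). Hence every object of $\sH_\lambda$ has left and right duals.

Take $\gamma=\bigoplus_w\Delta_w$. The ring $H^*(\mathsf A)$ is the $B$-equivariant cohomology of a holonomic complex on $G/B$. So it is a finite module over $H^*(BT)$, which acts centrally. The DG algebra $\mathsf A$ is triangular for the Bruhat order. Its diagonal entries are polynomial algebras, and hence smooth. Its other entries have finitely generated cohomology, so they are perfect over these algebras, on either side and as bimodules. A triangular DG algebra glued from two smooth ones along a perfect bimodule is smooth \cite[Theorem 3.24]{LS}. By induction $\mathsf A$ is smooth, and Theorem \ref{General} applies.

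The category $\cH_\lambda$ is compactly generated by the $!$-extensions of compact generators on the cells, and these are coherent. Its compact objects thus form a thick subcategory of $\sH_\lambda$ with one generator. It is an ideal, since convolution with a dualizable object preserves compactness. Let $Y_\lambda$ be its support.

The monoidal functor $\Psi:\Ind\sH_\lambda\to\cH_\lambda$ restricts to an equivalence on the ideal corresponding to $Y_\lambda$. So $\cH_\lambda$ is stratified by Lemma \ref{Transfer}(2). The atoms at points of $Y_\lambda$ have nonzero images which annihilate one another. The image of any other atom is annihilated by all of $\cH_\lambda$, and so is zero.
\end{proof}

\subsection{Proof of Theorem \ref{Main}(1)--(3)}
Let $e_\lambda\in\D(G_K)$ be the pushforward of the multiplicative rank one connection on $B$ attached to $\lambda$. Put $\cP=\D(G/_\lambda B)$ and $\Q=\D(B_\lambda\backslash G)$. Then $\D(G_K)$, $\cP$, $\Q$ and $\cH_\lambda$ are the categories of equivariant functors between the two $G$-categories $\D(G_K)$ and $\cP$. We denote their convolution products by juxtaposition. The products $PQ$, with $P\in\cP$ and $Q\in\Q$, generate the ideal $\gen{e_\lambda}$.

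If $0\neq P\in\cP$, then $QP\neq0$ for some $Q\in\Q$. Indeed, by self-duality of $\D(G_K)$ there is $D\in\D(G_K)$ such that $D\star P$ has nonzero $!$-fiber at the identity. The fiber there of $e_\lambda\star D\star P$ agrees with that of $D\star P\star e_\lambda$, and $P\star e_\lambda$ is a nonempty sum of shifts of $P$.

\begin{Lemma}\label{Induce}
If $F$ is an atom of $\cH_\lambda$, then $PFQ$ is an atom of $\D(G_K)$ for all $P\in\cP$ and $Q\in\Q$.
\end{Lemma}

\begin{proof}
Suppose $NYPFQ\neq0$ with $N,Y\in\D(G_K)$. Then $Q'NYPF\neq0$ for some $Q'\in\Q$. So $F$ lies in the ideal of $\cH_\lambda$ generated by $Q'NYP$, and hence $PFQ\in\gen N$.
\end{proof}

By Proposition \ref{Hecke} and Lemma \ref{Induce}, the ideal $\gen{e_\lambda}$ is generated by atoms. By Lemma \ref{Transfer}(1), so is the ideal $\D_\lambda=\gen{\res e_\lambda}$ of $\D(G)$.

By \cite{BZGO}, the bimodule $\D(G/[B,B])$ is a Morita equivalence from $\D(G)$ to the universal Hecke category. Hence the constant sheaf on $[B,B]$ generates $\D(G)$ as an ideal. This sheaf is pulled back to $B$ from $\D(T)\simeq\QCoh(\LTd/X^\bullet(T))$, which is generated under colimits by the field-valued points of $\LTd$ \cite{NeeChrom}. So the ideals $\D_\lambda$ generate $\D(G)$. Thus $\D(G)$ is stratified, and parts (1) and (2) follow from Lemma \ref{Atoms}.

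The ideal $\D_\lambda$ is unchanged by enlarging $K$. It is also unchanged by the action of $\Wext$, since intertwining functors identify the corresponding $G$-categories $\cP$. So it depends only on the image of $\lambda$ in $|\LTd|/\Wext$. If $\lambda$ and $\lambda'$ have different images, then $\res e_\lambda\star N\star\res e_{\lambda'}=0$ for all $N$. Indeed, its restriction to $BwB$ is an object of $\QCoh(\LTd/X^\bullet(T))$ which has the sheaves of two distinct points as tensor factors. Thus each minimal ideal lies in exactly one $\D_\lambda$, which defines the subsets $\widehat G_\lambda$.

The products $QP$ generate $\cH_\lambda$ as an ideal. Otherwise they would annihilate a nonzero atom $F$, which would force $\cP F=0$ and so $F=0$. In a stratified category, the ideal generated by a product of ideals is their intersection. It follows that $\I\mapsto\gen{\cP\I\Q}$ and $\mathcal J\mapsto\gen{\Q\mathcal J\cP}$ are inverse bijections between the ideals of $\cH_\lambda$ and the ideals of $\D(G_K)$ contained in $\gen{e_\lambda}$. For $K=k$ this identifies $\widehat G_\lambda$ with $Y_\lambda$. In general, restriction of atoms gives a surjection $Y_\lambda\to\widehat G_\lambda$. This proves (3).\hfill\qedsymbol

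\subsection{Proof of Theorem \ref{Main}(4)}
Let $\mathrm{IC}_w\in\sH_0$ be the simple object attached to $w\in W$. Order the two-sided cells so that the thick subcategory $\sH_{\leq c}$ generated by the $\mathrm{IC}_w$ in cells $\leq c$ is an ideal, and define $\sH_{<c}$ similarly. Put
\[S_c=\supp\sH_{\leq c}\setminus\supp\sH_{<c}\subseteq\Spc\sH_0.\]
These sets cover $\Spc\sH_0$. They are disjoint by the intersection formula, since for $c\neq c'$ the ideal $\sH_{\leq c}\cap\sH_{\leq c'}$ is contained in $\sH_{<c}$ or in $\sH_{<c'}$. A nonzero object of $\sH_0$ does not annihilate all compact objects of $\cH_0$, so $Y_0$ contains every closed point. It therefore suffices to show that $S_c$ contains exactly one closed point of $\Spc\sH_0$.

Fix $w\in c$. The DG algebra of endomorphisms of $\bigoplus_v\mathrm{IC}_v$ has no negative cohomology and has semisimple $H^0$. So each simple $H^0$-module lifts to a DG module \cite{KN}. Thus there is an object $M_w$ such that $\uHom(\mathrm{IC}_v,M_w)$ is $k$ for $v=w$ and zero otherwise. It lies in $\sH_0$ by smoothness. The object $X=\mathrm{IC}_w^\vee\star M_w$ is nonzero and lies in $\sH_{\leq c}$. By duality it is annihilated by $\sH_{<c}$, since $M_w$ is right orthogonal to this ideal. So $\supp X$ is a nonempty closed set contained in $S_c$, and it contains a closed point.

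For uniqueness, we use the following facts about the value $a=a(c)$ of Lusztig's function and the asymptotic ring \cite[Chapters 13--15 and Proposition 18.4]{Lus}. For $x,y\in c$, the complex $\mathrm{IC}_x\star\mathrm{IC}_y$ has no constituents from $c$ in degrees above $a$. Those in degree $a$ are given by the product $t_xt_y$. Moreover, $t_xt_zt_y\neq0$ for some $z\in c$. Consequently, in $\sH_{\leq c}/\sH_{<c}$ with its induced $t$-structure, convolution shifted by $a$ is right $t$-exact. It induces a right exact product on the heart.

Let $X,X'$ be objects whose supports are closed points lying in $S_c$. Then they belong to $\sH_{\leq c}$ and are nonzero in the quotient. Choose simple quotients $\mathrm{IC}_x$ and $\mathrm{IC}_y$ of their top cohomologies there, and choose $z$ as above. By right exactness, a cohomology object of $X\star\mathrm{IC}_z\star X'$ surjects onto an object of class $t_xt_zt_y\neq0$. So the supports of $X$ and $X'$ meet, and the two points are equal.\hfill\qedsymbol

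\subsection{Proof of Corollary \ref{Supports}}
The $\D$-modules acting by zero on $\C$ form an ideal. By Theorem \ref{Main}(1) it corresponds to the complement of $\supp\C$, which gives the second claim. For $x\in\supp\C$, let $\C_x$ be the $G$-subcategory generated by $x\star\C$. It is nonzero and is annihilated by all other minimal ideals, so its support is $\{x\}$. These subcategories generate $\C$, because the minimal ideals generate $\D(G)$. Finally, an equivariant functor $\C\to\C'$ kills $\C_x$ whenever $x\notin\supp\C'$.\hfill\qedsymbol

\end{document}
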